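\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Discontinuity of entropy and drift]{Discontinuity of entropy and drift for finitely supported random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erschler and Kaimanovich asked whether the entropy and the drift of a random walk on a finitely generated group vary continuously with the step distribution when its finite support is kept fixed. By filling a rank two cusp group along all slopes at once, we construct an amenable group on which both invariants are discontinuous at almost every measure with a given finite generating support. We also construct groups on which the drift is discontinuous among symmetric measures.
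\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the dependence of the asymptotic entropy $h(\mu)$ and the drift $\ell(\mu)$ of a random walk on its step distribution $\mu$. Let $G$ be a group with a finite symmetric generating set $S$, and let $\Prob(S)$ be the open simplex of probability measures whose support is exactly $S$. Both $h$ and $\ell$ are upper semicontinuous on $\Prob(S)$. The basic problem about their regularity is the following; see \cite{Ers11,EK13} and the survey \cite{GL13}.

\begin{question}[Erschler and Kaimanovich]\label{q:main}
Are the entropy and the drift continuous on $\Prob(S)$ for every $G$ and $S$?
\end{question}

\noindent The answer is positive for many groups. For hyperbolic groups, continuity was proved by Erschler--Kaimanovich \cite{EK13}, Lipschitz continuity by Ledrappier \cite{Led13}, and analyticity by Gou\"ezel \cite{Gou17}. Mathieu--Sisto \cite{MS20} obtained regularity results for acylindrically hyperbolic groups. More recently, Silva proved continuity of the entropy for a large class of wreath products \cite{Sil25} and for free solvable groups \cite{Sil26}. Examples of discontinuity go back to Erschler \cite{Ers11}, but in all those known to us the support changes in the limit.

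We answer Question \ref{q:main} in the negative, for both invariants.

Our construction has a loose analogue in the work of Bogachev--Kosenko--Tiozzo \cite{BKT25} on the singularity conjecture. They show that a strict inequality caused by a cusp survives in all sufficiently deep Dehn fillings, and they need only a one-sided estimate for the entropy to see it. We work with the cusp group $\Z^2$ itself, so no hyperbolic geometry is involved. A walk on $\Z^2$ with non-zero mean stays transient after filling a slope, unless the mean is parallel to that slope. We close up these fillings into long cycles and arrange the cycles, with every slope represented, along a tree. A typical walk passes through all of them, whereas a walk with rational mean is stopped. A lamp at the root detects the difference, and a one-sided estimate shows that the rest of the group cannot compensate for it.

\begin{theorem}\label{th:main}
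There is a group $G$, which is a semidirect product of a locally finite group by $\Z^2$, and a symmetric generating set $S$ of seven elements with the following property. For Lebesgue almost every $\mu\in\Prob(S)$ there is $\eta>0$ such that
\[
\limsup_{n\to\infty} h(\mu_n)\le h(\mu)-\eta
\qquad\text{and}\qquad
\limsup_{n\to\infty} \ell(\mu_n)\le \ell(\mu)-\eta
\]
whenever $\mu_n\to\mu$ and the measures $\mu_n\in\Prob(S)$ have rational weights. In particular, $h$ and $\ell$ are discontinuous almost everywhere on $\Prob(S)$.
\end{theorem}

One cannot replace ``almost everywhere'' by ``everywhere'', since a semicontinuous function is continuous on a residual set. The tree of cycles is modelled on the bubble graphs of Kotowski--Vir\'ag \cite{KV15}. The relation between lamps and the range of a walk goes back to Kaimanovich--Vershik \cite{KV83}; for permutational wreath products see Bartholdi--Erschler \cite{BE12} and Amir--Vir\'ag \cite{AV17}.

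The points of discontinuity found in Theorem \ref{th:main} are not symmetric measures. For the drift, symmetry does not restore continuity.

\begin{theorem}\label{th:symmetric}
For every $\eta>0$ there are a group $H$, a symmetric generating set $S$ of eight elements, and symmetric measures $\mu_n\to\mu$ in $\Prob(S)$ such that $\ell(\mu)>0$ and $\ell(\mu_n)\le\eta\,\ell(\mu)$ for all $n$.
\end{theorem}

Here again we impose deeper and deeper relations, each family of which helps one of the walks $\mu_n$ and is of almost no use to $\mu$. The construction uses central extensions in the manner of Hall \cite{Hal54} and an encoding by words with small overlaps, as in Olshanskii \cite{Ols99}. Benjamini \cite{Ben91} exploited the different statistics of comparable walks on a tree to show that the Liouville property of graphs is unstable.

We do not know whether the entropy is continuous among symmetric measures; see Section \ref{sec:concluding}.

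\section{Preliminaries}

\subsection{Random walks}

For a finitely supported probability measure $\mu$ on $G$, let $Z_n$ be the product of $n$ independent elements with law $\mu$. Write $|\cdot|$ for the word length with respect to $S$, and $\mathsf H$ for the Shannon entropy. Then
\[
h(\mu)=\lim_{n\to\infty}\frac{\mathsf H(Z_n)}{n},\qquad
\ell(\mu)=\lim_{n\to\infty}\frac{\E|Z_n|}{n}.
\]
By Kingman's theorem, $|Z_n|/n\to\ell(\mu)$ almost surely. We put $\mu_{\min}=\min_{s\in S}\mu(s)$.

We use two standard facts. First, if $F_n\ge0$ are continuous functions of $\mu$ with $F_{n+m}\le F_n+F_m$, then $\lim F_n/n=\inf F_n/n$ is upper semicontinuous. Second, the lazy measure $\frac12(\delta_1+\mu)$ has entropy $h(\mu)/2$ and drift $\ell(\mu)/2$. Indeed, the lazy walk at time $n$ is the $\mu$-walk at an independent binomial time, and that time has entropy $O(\log n)$.

\subsection{Fillings of the cusp group}\label{sec:fillings}

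Let $a,b$ be a basis of $\Z^2$. A \emph{slope} is a primitive element $\lambda\in\Z^2$, up to sign. Filling it produces the quotient $\Z^2/\langle\lambda\rangle\cong\Z$, so slopes correspond to surjections $\varphi\colon\Z^2\to\Z$, up to sign. We extend $\varphi$ linearly to $\R^2$ and set
\[
U(\varphi)=\max\{|\varphi(a)|,|\varphi(b)|\}\ge1 .
\]
For even $N$, let $C(\varphi,N)$ be the set $\Z/N\Z$, on which $g\in\Z^2$ acts by adding $\varphi(g)$. These cycles converge to the filling $\Z^2/\langle\lambda\rangle$ as $N\to\infty$. We call the points $0$ and $N/2$ the \emph{ports} of $C(\varphi,N)$.

\subsection{Networks}

An irreducible Markov chain with a symmetric transition matrix is the random walk on the network whose conductances are the transition probabilities. It is transient if and only if there is a unit flow of finite energy from a vertex to infinity. By the Nash-Williams criterion, it is recurrent if some vertex is separated from infinity by disjoint finite cutsets whose total conductances $\kappa_k$ satisfy $\sum_k\kappa_k^{-1}=\infty$. See \cite[Chapter 2]{LP16} for both statements.

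\section{Auxiliary results}

In Sections \ref{sec:conductance}--\ref{sec:splitting} the measure $\mu$ is a positive probability vector on the seven letters
\[
S=\{a^{\pm1},b^{\pm1},c_0,c_1,t\},
\]
and its \emph{mean} is
\[
v(\mu)=\bigl(\mu(a)-\mu(a^{-1})\bigr)\,a+\bigl(\mu(b)-\mu(b^{-1})\bigr)\,b\in\R^2 .
\]

\subsection{The conductance of a deep filling}\label{sec:conductance}

Let $c_0,c_1,t$ act trivially on $C(\varphi,N)$. Denote by $\kappa=\kappa(\varphi,N,\mu)$ the probability that the $\mu$-walk started at $0$ reaches $N/2$ before its first return to $0$; a step that stays at $0$ counts as a return. By translation invariance, $\kappa$ is unchanged if the two ports are exchanged. The next lemma says that the transience of the filling is inherited by the cycles, uniformly in $N$.

\begin{lemma}\label{lem:conductance}
Put $U=U(\varphi)$ and $m=\varphi(v(\mu))$, and assume $N\ge4U$.
\begin{enumerate}
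\item If $m\neq0$, then $\kappa^{-1}\le 4U^6/(\mu_{\min}m^2)$.
\item If $m=0$, then $\kappa^{-1}\ge \mu_{\min}N/(25U^6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the law on $\Z$ of the displacement in one step. It has mean $m$ and is supported in $[-U,U]$. Write
\[
1-\sum_y\theta(y)e^{isy}=A(s)-iB(s)
\]
with $A,B$ real. For $|s|\le\pi$ we have
\begin{equation}\label{eq:AB}
\frac{\mu_{\min}s^2}{5U^2}\le A(s)\le\frac{U^2s^2}{2},\qquad |B(s)-ms|\le\frac{U^3|s|^3}{6}.
\end{equation}
Only the first inequality needs an explanation. There are integers $\alpha,\beta\in[-U,U]$ with $\alpha\varphi(a)+\beta\varphi(b)=1$. Hence
\[
\frac{4s^2}{\pi^2}\le|1-e^{is}|^2\le 2U^2\bigl(|1-e^{i\varphi(a)s}|^2+|1-e^{i\varphi(b)s}|^2\bigr)\le\frac{2U^2A(s)}{\mu_{\min}} .
\]

Let $J$ be the set of the $N/2$ numbers $2\pi j/N\in(-\pi,\pi]$ with $j$ odd, and let $Q$ be the transition operator on the cycle. The function
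\[
f(x)=\frac2N\sum_{s\in J}\frac{e^{isx}}{A(s)-iB(s)}
\]
satisfies $(I-Q)f=\delta_0-\delta_{N/2}$ and $f(N/2)=-f(0)$. It is harmonic away from the ports. Stopping the walk at its first return to the set of ports therefore gives $1=\kappa\,(f(0)-f(N/2))$. Taking real parts,
\begin{equation}\label{eq:fourier}
\frac1\kappa=\frac4N\sum_{s\in J}\frac{A(s)}{A(s)^2+B(s)^2}.
\end{equation}

Suppose that $m\ne0$. If $s^2\le3|m|/U^3$, then $|B(s)|\ge|ms|/2$, and the summand is at most $A/B^2\le2U^2/m^2$. Otherwise it is at most $1/A\le5U^5/(3\mu_{\min}|m|)$. Since $|m|\le U$, both bounds are at most $2U^6/(\mu_{\min}m^2)$. This proves (1).

Suppose that $m=0$. All summands are positive, and we keep only $s=2\pi/N$. As $Us\le3$, \eqref{eq:AB} gives $A^2+B^2\le U^4s^4/2$. The summand is thus at least $2\mu_{\min}/(5U^6s^2)$, which proves (2).
\end{proof}

\subsection{A tree of fillings}\label{sec:tree}

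Fix a sequence $\varphi_0,\varphi_1,\dots$ of surjections $\Z^2\to\Z$ in which every surjection occurs infinitely often and $U(\varphi_k)\le k+1$. Put $N_k=4^{k+1}$. For each binary word $w$ of length $k\ge0$, take a copy $C_w$ of $C(\varphi_k,N_k)$, with ports $i_w=0$ and $o_w=N_k/2$. Let $X$ be the disjoint union of the $C_w$, with root $x_0=i_\emptyset$.

The group $\Z^2$ acts on $X$. For $j=0,1$, let $c_j$ be the involution of $X$ that exchanges $o_w$ and $i_{wj}$ for every $w$ and fixes all other points. Let $a,b,c_0,c_1$ act on $X\times\Z/2\Z$ through the first coordinate, and let $t$ exchange $(x_0,0)$ and $(x_0,1)$. We define $G$ to be the permutation group of $X\times\Z/2\Z$ generated by $S$, acting on the right. It also acts on $X$, where $t$ acts trivially.

\begin{lemma}\label{lem:structure}
The group $G$ is a semidirect product of a locally finite normal subgroup by $\Z^2$.
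\end{lemma}

\begin{proof}
The action of $\Z^2$ is faithful: a non-zero element survives under some $\varphi$, and this $\varphi$ occurs with arbitrarily large $N_k$. The elements $gsg^{-1}$, with $g\in\Z^2$ and $s\in\{c_0,c_1,t\}$, generate a normal subgroup $G_0$, and $G=G_0\Z^2$. As $\Z^2$ is torsion-free, it suffices to show that $G_0$ is locally finite.

Consider the generators with $g$ in a finite set $B\subset\Z^2$. Call the sets $\{x_0\}$ and $\{o_w,i_{w0},i_{w1}\}$ \emph{junctions}. Each of these generators moves a point only within a set $YB^{-1}\times\Z/2\Z$, where $Y$ is a junction. Since $U(\varphi_k)/N_k\to0$, all but finitely many of these sets are disjoint from all the others. Each has at most $6|B|$ elements, so the orbits of the generated subgroup have bounded size. The subgroup therefore embeds in a Cartesian power of a finite group. Being finitely generated, it is finite.
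\end{proof}

\begin{proposition}\label{prop:type}
Let $\mu\in\Prob(S)$ and $v=v(\mu)$.
\begin{enumerate}
\item If $\varphi(v)=0$ for some surjection $\varphi$, then the $\mu$-walk on $X$ is recurrent.
\item The $\mu$-walk on $X$ is transient if no $\varphi_k(v)$ vanishes and
\begin{equation}\label{eq:diophantine}
\sum_{k\ge0}\frac{(k+1)^6}{2^k\,\varphi_k(v)^2}<\infty .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The cycles are finite, so we may watch the walk at its successive visits to the ports. Put $\kappa_k=\kappa(\varphi_k,N_k,\mu)$. The resulting chain moves between $i_w$ and $o_w$ with probability $\kappa_{|w|}$ in either direction. It moves between $o_w$ and $i_{wj}$ with probability $\mu(c_j)$ in either direction, and otherwise stays in place. Its transition matrix is thus symmetric, although the walk on $X$ need not be reversible.

The $2^k$ edges $\{i_w,o_w\}$ with $|w|=k$ form a cutset of conductance $2^k\kappa_k$. The unit flow from $x_0$ that splits equally at every junction has energy $\sum_k2^{-k}\kappa_k^{-1}+O(\mu_{\min}^{-1})$. Hence the walk is transient if and only if
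\[
\sum_k2^{-k}\kappa_k^{-1}<\infty .
\]
In case (1), Lemma \ref{lem:conductance}(2) shows that the terms with $\varphi_k=\varphi$ tend to infinity. In case (2), the series converges by Lemma \ref{lem:conductance}(1).
\end{proof}

\subsection{A one-sided estimate for the entropy and the drift}\label{sec:splitting}

\begin{proposition}\label{prop:splitting}
There are functions $r,\iota,\tau\colon\Prob(S)\to[0,\infty)$ such that
\[
h=(2\log2)\,r+2\iota,\qquad \ell=r+2\tau .
\]
The functions $\iota$ and $\tau$ are upper semicontinuous, and $r(\mu)>0$ if and only if the $\mu$-walk on $X$ is transient.
\end{proposition}

\begin{proof}
Each $g\in G$ acts by $(x,\epsilon)g=(xg,\epsilon+f_g(x))$ for a finitely supported function $f_g\colon X\to\Z/2\Z$. Think of a word in $S$ as moving all points of $X$ simultaneously. Each letter $t$ changes the value of $f_g$ at exactly one point, namely the point that has been brought to $x_0$ at that moment.

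We realize the lazy walk $Z_n$ as follows. Let $\sigma_1,\sigma_2,\dots$ be independent symbols. Each is equal to $s\in S\setminus\{t\}$ with probability $\mu(s)/2$, to a special symbol $*$ with probability $\mu(t)$, and to $1$ otherwise. Replace every $*$ by $t$ or $1$ according to an independent fair coin. The resulting steps have law $\frac12(\delta_1+\mu)$.

Let $R_n$ be the set of points of $X$ that are at $x_0$ at some time $j\le n$ with $\sigma_j=*$. The symbols $\sigma_1,\dots,\sigma_n$ determine $R_n$ and the action of $Z_n$ on $X$. Given these symbols, $f_{Z_n}$ is uniformly distributed among the functions supported in $R_n$. Therefore
\begin{equation}\label{eq:range}
\mathsf H(Z_n\mid\sigma_1,\dots,\sigma_n)=(\log2)\,\E|R_n|,\qquad \E|\supp f_{Z_n}|=\tfrac12\,\E|R_n| .
\end{equation}

Let $q_i$ be the probability that the point starting at $x_0$ is never at $x_0$ when a $*$ occurs during the first $i$ steps. Counting each point of $R_n$ at the last time it qualifies, we get $\E|R_n|=\mu(t)\sum_{i<n}q_i$. Hence
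\[
\frac{\E|R_n|}{n}\longrightarrow r(\mu):=\mu(t)\lim_{i\to\infty}q_i .
\]
If the walk on $X$ is recurrent, it has infinitely many chances to meet a $*$ at $x_0$, so $r(\mu)=0$. If it is transient, it leaves $x_0$ forever at the first step with positive probability, so $r(\mu)>0$.

\medskip
\emph{Entropy.} Let $I_n=I(Z_n;\sigma_1,\dots,\sigma_n)$ be the mutual information, a continuous function of $\mu$. By the data processing inequality and the independence of disjoint blocks of steps,
\[
I_{n+m}\le I\bigl((Z_n,Z_n^{-1}Z_{n+m});\sigma_1,\dots,\sigma_{n+m}\bigr)=I_n+I_m .
\]
Thus $\iota=\lim I_n/n$ is upper semicontinuous. By \eqref{eq:range}, $\mathsf H(Z_n)=(\log 2)\E|R_n|+I_n$. Dividing by $n$ gives $h/2=(\log2)r+\iota$.

\medskip
\emph{Drift.} Let $|g|_0$ be the least number of letters other than $t$ in a word representing $g$. We claim that
\[
|g|=|g|_0+|\supp f_g| .
\]
Every word for $g$ contains at least $|\supp f_g|$ letters $t$, which gives one inequality. For the other, take a word realizing $|g|_0$, and delete pairs of letters $t$ acting on the same point for as long as possible. This does not change $g$ and leaves exactly $|\supp f_g|$ letters $t$.

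Since $|\cdot|_0$ is subadditive, $\tau=\lim\E|Z_n|_0/n$ is upper semicontinuous. By \eqref{eq:range}, $\ell/2=r/2+\tau$.
\end{proof}

\subsection{Symmetric walks on the free group}

The remaining two lemmas are needed only for Theorem \ref{th:symmetric}. From now on, $F$ is the free group on two generators, again denoted by $a,b$, and we identify $F$ with its Cayley tree. Let $d_a(x,y)$ and $d_b(x,y)$ be the numbers of $a$-edges and $b$-edges in the segment $[x,y]$. A segment of length $m$ is \emph{$\gamma$-unbalanced} if $d_a-d_b\ge\gamma m$ on it.

For $0\le p<1/6$, let $(X_j)$ be the walk on $F$ started at $1$ with step distribution
\[
\theta_p(1)=\tfrac13,\qquad\theta_p(a^{\pm1})=\tfrac16+p,\qquad\theta_p(b^{\pm1})=\tfrac16-p .
\]

\begin{lemma}\label{lem:unbalanced}
\begin{enumerate}
\item For every $p>0$ there is $\gamma>0$ such that the following holds for each $\rho\in(0,1)$. With probability tending to $1$ as $N\to\infty$, every segment of length $\lfloor\rho N\rfloor$ in the subtree $\{X_0,\dots,X_N\}$ is $\gamma$-unbalanced.
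\item For every $\gamma>0$, the proportion of $\gamma$-unbalanced words among the reduced words of length $m$ decays exponentially in $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Kingman's theorem, $d_s(1,X_j)/j$ converges to a constant $\lambda_s$ for $s=a,b$. We first check that $\lambda_a>\lambda_b$, by the classical computation of \cite{DM61}.

Let $z_s=z_{s^{-1}}$ be the probability that the walk ever visits the generator $s$, and let $c>0$ be the probability that it never returns to $1$. Conditioning on the first step gives
\[
cz_s=\theta_p(s)(1-z_s^2).
\]
Hence $1>z_a>z_b>0$. The probability $\nu_s=\nu_{s^{-1}}$ that the limit word begins with $s$ satisfies $\nu_s=z_s(1-\nu_s)$. Now multiply $X_j$ on the left by an independent step and let $j\to\infty$. The mean change of $d_s(1,X_j)$ converges to
\[
\lambda_s=2\theta_p(s)(1-2\nu_s)=\frac{2cz_s}{(1+z_s)^2}.
\]
The last expression increases with $z_s\in(0,1)$, so $\lambda_a>\lambda_b$.

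Put $2\gamma=(\lambda_a-\lambda_b)/(\lambda_a+\lambda_b)$. For every $\epsilon>0$, with probability tending to $1$,
\[
\bigl|d_s(X_i,X_j)-\lambda_s|i-j|\bigr|\le\epsilon N\qquad(0\le i,j\le N,\ s=a,b).
\]
Indeed, this holds with $\epsilon/2$ for $i,j$ in a grid of bounded cardinality, and both terms are $1$-Lipschitz in $i$ and in $j$. On this event, a segment $[X_i,X_j]$ of length $m$ has $d_a-d_b\ge2\gamma m-4\epsilon N$. It remains to take $\epsilon=\gamma\rho/8$.

(2) In a uniform reduced word, the type ($a$ or $b$) of the successive letters is a symmetric two-state Markov chain, which changes state with probability $2/3$. The claim is the large deviation bound for this chain \cite[Section 3.1]{DZ98}.
\end{proof}

\subsection{Words with small overlaps}

Let $[\,\cdot\,]$ be the substitution $0\mapsto ab$, $1\mapsto bb$. To a binary string $w$ of length $B$ we associate the positive word
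\[
\pi(w)=\prod_{j=0}^{15}aab\,[j]\,[w]\in F,
\]
where $j$ is written with four binary digits. It consists of sixteen blocks and has length $P=16(2B+11)$.

\begin{lemma}\label{lem:overlap}
For fixed $B$, a subtree of $F$ with at most $L$ edges contains the segment $[x,x\pi(w)]$ for at most $4L/P$ pairs $(x,w)$.
\end{lemma}

\begin{proof}
Suppose that two such segments share at least $P/4$ edges. Both words are positive, so they run through the common part in the same direction. This part contains a whole block of the first word. The subword $aa$ occurs only at the beginning of a block, so this block is also a block of the second word. It determines $j$ and $w$, and hence the two pairs coincide.

Now choose a root in the subtree. From one of its endpoints, each segment runs towards the root for at least $P/2$ edges. Mark the first $P/4$ of these edges. If two segments have a common marked edge, then they share the next $P/4$ edges towards the root. Therefore different pairs mark disjoint sets of edges.
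\end{proof}

\section{Proof of main theorems}

\subsection{Fillings along all slopes and proof of Theorem \ref{th:main}}

Let $G$ and $S$ be as in Section \ref{sec:tree}. The algebraic assertion is Lemma \ref{lem:structure}.

The set of $v\in[-1,1]^2$ with $|\varphi_k(v)|<(k+1)^{-2}$ has area $O((k+1)^{-2})$. By the Borel--Cantelli lemma, almost every $v$ satisfies the hypothesis of Proposition \ref{prop:type}(2). The map $\mu\mapsto v(\mu)$ is affine of rank two. Consequently the walk on $X$ is transient, and $r(\mu)>0$, for almost every $\mu\in\Prob(S)$.

Fix such a $\mu$, and let $\mu_n\to\mu$ have rational weights. Each $v(\mu_n)$ is a rational vector, so it lies in the kernel of some surjection $\varphi$. Propositions \ref{prop:type}(1) and \ref{prop:splitting} give $r(\mu_n)=0$. By upper semicontinuity of $\iota$ and $\tau$,
\begin{align*}
\limsup_n h(\mu_n)&=2\limsup_n\iota(\mu_n)\le2\iota(\mu)=h(\mu)-(2\log2)\,r(\mu),\\
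\limsup_n \ell(\mu_n)&=2\limsup_n\tau(\mu_n)\le2\tau(\mu)=\ell(\mu)-r(\mu).
\end{align*}
The theorem follows with $\eta=r(\mu)$. \qed

\subsection{Symmetric measures and proof of Theorem \ref{th:symmetric}}

Let $S=\{a^{\pm1},b^{\pm1},u^{\pm1},t^{\pm1}\}$, and fix a small $\varepsilon>0$. For $0\le p<1/6$, define a symmetric measure $\mu^p$ by
\[
\mu^p(t^{\pm1})=\tfrac{1-\varepsilon}{2},\quad
\mu^p(u^{\pm1})=\tfrac\varepsilon6,\quad
\mu^p(a^{\pm1})=\varepsilon\bigl(\tfrac16+p\bigr),\quad
\mu^p(b^{\pm1})=\varepsilon\bigl(\tfrac16-p\bigr).
\]
We take $\mu=\mu^0$ and $\mu_n=\mu^{p_n}$, where $p_n=1/(12n)$ and $n\ge1$.

Cut the sequence of steps after every letter other than $t^{\pm1}$. This produces independent, identically distributed blocks $t^{\xi_j}s_j$, in which $\xi_j$ is independent of $s_j$. Let $X_j$ be the image of $s_1\cdots s_j$ in $F$ under $u\mapsto1$. It is the walk with step distribution $\theta_p$.

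The variable $\xi=\xi_1$ is a simple random walk stopped at an independent geometric time of mean $(1-\varepsilon)/\varepsilon$. It is symmetric, and $\E|\xi|\le\E\xi^2\le1/\varepsilon$. As $\varepsilon\to0$, the law of $\sqrt\varepsilon\,\xi$ converges to a Laplace distribution. So there is an absolute constant $k_0>0$ such that, for small $\varepsilon$,
\begin{equation}\label{eq:K}
\PP(|\xi|\ge K)\ge\tfrac12,\qquad\text{where } K=k_0\,\varepsilon^{-1/2}\ge1 .
\end{equation}

\medskip
\emph{Step 1: choice of the scales.} Let $\gamma_n$ be given by Lemma \ref{lem:unbalanced}(1) for $p_n$. For an integer $T_n$ to be chosen, put $m_n=\lfloor2^{-n}T_n/(4K)\rfloor$. Let $\Omega_n$ be the set of possible values $\omega$ of $(\xi_1,\dots,\xi_{T_n};X_0,\dots,X_{T_n})$ such that
\begin{itemize}
\item $\sum_j|\xi_j|\le2T_n/\varepsilon$, and
\item every segment of length $m_n$ in the subtree $D_\omega=\{X_0,\dots,X_{T_n}\}$ is $\gamma_n$-unbalanced.
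\end{itemize}
By Lemma \ref{lem:unbalanced} and the law of large numbers, we can choose $1000\le T_1<T_2<\cdots$ so large that $m_n\ge1$ and
\begin{enumerate}
\item[(a)] for the walk $\mu_n$, the set $\Omega_n$ has probability at least $1-\varepsilon$;
\item[(b)] the proportion of $\gamma_n$-unbalanced words among the reduced words of length $m_n$ is at most $2^{-n-1}/(m_n+1)$.
\end{enumerate}

There are at most $5^{T_n}$ paths $(X_j)$ and at most $(6e/\varepsilon)^{T_n}$ vectors $(\xi_j)$ satisfying the first condition. Hence $|\Omega_n|\le(100/\varepsilon)^{T_n}$. We can therefore label the elements $\omega\in\Omega_n$ by distinct binary strings $w$ of length $B_n=\lceil T_n\log_2(100/\varepsilon)\rceil$. Put $\pi_\omega=\pi(w)$. This word has length $P_n=16(2B_n+11)\ge T_n$. The $P_n$ are distinct, so the words $\pi_\omega$, $\omega\in\bigcup_n\Omega_n$, are all different.

\medskip
\emph{Step 2: the group.} Let $M=\Z[F]$, with basis $(e_x)_{x\in F}$ and the left action of $F$. To $\omega\in\Omega_n$ we attach the element
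\[
f_\omega=\sum_{j=1}^{T_n}\xi_je_{X_{j-1}}\in M,
\]
which is supported in $D_\omega$. Define an $F$-equivariant bilinear map $\beta\colon M\times M\to M$ by
\[
\beta(e_x,e_y)=\begin{cases}xf_\omega&\text{if }x^{-1}y=\pi_\omega\text{ for some }\omega,\\0&\text{otherwise.}\end{cases}
\]
Let $\Lambda$ be the group $M\times M$ with multiplication
\[
(f,g)(f',g')=\bigl(f+f'+\beta(g,g'),\,g+g'\bigr).
\]
We set $H=\Lambda\rtimes F$, $t=(e_1,0)$ and $u=(0,e_1)$. Then $S$ generates $H$. We identify $M$ with the central subgroup $M\times\{0\}$ of $\Lambda$.

The commutator of $u$ and $\pi_\omega u\pi_\omega^{-1}$ equals $\beta(e_1,e_{\pi_\omega})-\beta(e_{\pi_\omega},e_1)$. The second term vanishes because $\pi_\omega^{-1}$ is not a positive word. The commutator is thus $f_\omega$, and
\begin{equation}\label{eq:shortcut}
|f_\omega|\le4P_n+4\qquad(\omega\in\Omega_n),
\end{equation}
where $|\cdot|$ is the word length in $H$.

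Let $Y_T$ be the product of the first $T$ blocks. Since $M$ is central in $\Lambda$,
\begin{equation}\label{eq:factor}
Y_T=f_T\cdot s_1\cdots s_T,\qquad f_T=\sum_{j=1}^T\xi_je_{X_{j-1}}\in M .
\end{equation}
A block has mean duration $1/\varepsilon$. By Kingman's theorem and the law of large numbers,
\begin{equation}\label{eq:blocks}
\frac{\ell(\mu^p)}{\varepsilon}=\lim_{T\to\infty}\frac{\E|Y_T|}{T}=\inf_T\frac{\E|Y_T|}{T}.
\end{equation}

\medskip
\emph{Step 3: the walks $\mu_n$ are slow.} Take $p=p_n$ and $T=T_n$. If the first $T$ blocks give an element of $\Omega_n$, then $|Y_T|\le T+4P_n+4$ by \eqref{eq:shortcut} and \eqref{eq:factor}. Otherwise we use $|Y_T|\le T+\sum_j|\xi_j|$. By (a) and the Cauchy--Schwarz inequality, the integral of each $|\xi_j|$ over this second event is at most $1$. So $\E|Y_T|\le2T+4P_n+4$, and \eqref{eq:blocks} yields
\begin{equation}\label{eq:upper}
\ell(\mu_n)/\varepsilon\le128\log_2(100/\varepsilon)+3 .
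\end{equation}

\medskip
\emph{Step 4: short elements of $M$.} We claim that if $f\in M$ has word length $L$ in $H$, then one can choose, for each $n$, at most $4L/P_n$ subtrees $xD_\omega$ with $x\in F$ and $\omega\in\Omega_n$ whose union $W$, taken over all $n$, satisfies
\begin{equation}\label{eq:cover}
\sum_{y\notin W}|f(y)|\le L .
\end{equation}

Take a word of length $L$ for $f$. Its prefixes project to a subtree of $F$ with at most $L$ edges. Evaluating the word shows that $f$ is a sum of terms of two kinds. Each letter $t^{\pm1}$ contributes a term $\pm e_x$. Each pair of letters $u^{\pm1}$ contributes a term $\pm\beta(e_x,e_y)$, where $x$ and $y$ belong to the subtree. A non-zero term of the second kind is supported in $xD_\omega$, where the segment $[x,x\pi_\omega]$ lies in the subtree. By Lemma \ref{lem:overlap}, there are at most $4L/P_n$ such pairs $(x,\omega)$ with $\omega\in\Omega_n$. This proves the claim.

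\medskip
\emph{Step 5: the walk $\mu$ is fast.} Take $p=0$ and any $T\ge1$, and let $I=[1,X_{T-1}]$. Each step increases the expected distance from $1$ by at least $1/3$. So $I$ has at least $T/3$ vertices on average.

Call a vertex of $I$ \emph{bad} if, for some $n$, it belongs to a $\gamma_n$-unbalanced subsegment of $I$ of length $m_n$. Given the length of $I$, its label is a uniform reduced word. By (b), each vertex is then bad with probability at most $\sum_{n\ge1}2^{-n-1}=1/2$.

Every vertex $y\in I$ occurs among $X_0,\dots,X_{T-1}$. Given the path $(X_j)$, the coefficient $f_T(y)$ is therefore the sum of a copy of $\xi$ and an independent symmetric variable. By \eqref{eq:K}, we have $|f_T(y)|\ge K$ with conditional probability at least $1/4$. Let $V$ be the number of vertices $y\in I$ that are not bad and satisfy $|f_T(y)|\ge K$. Then
\[
\E V\ge T/24 .
\]

Apply Step 4 to $f_T$, with $L=|f_T|$. For $\omega\in\Omega_n$, a subtree $xD_\omega$ meets $I$ in a segment, possibly empty. If this segment has at least $m_n$ edges, then all its vertices are bad, by the definition of $\Omega_n$. Otherwise it has at most $m_n$ vertices. Together with \eqref{eq:cover}, this gives
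\[
V\le\frac LK+\sum_{n\ge1}\frac{4L}{P_n}\,m_n\le\frac{2L}{K}.
\]
Hence $\E|f_T|\ge KT/48$. By \eqref{eq:factor} and \eqref{eq:blocks},
\begin{equation}\label{eq:lower}
\ell(\mu)/\varepsilon\ge\frac{k_0}{48\sqrt\varepsilon}-1 .
\end{equation}
For sufficiently small $\varepsilon$, the bounds \eqref{eq:upper} and \eqref{eq:lower} give $\ell(\mu)>0$ and $\ell(\mu_n)\le\eta\,\ell(\mu)$ for all $n$. \qed

\section{Examples}

\subsection{An explicit point of discontinuity}

On the group $G$ of Theorem \ref{th:main}, consider for $0\le s\le2$ the measures
\[
\nu_s(a^{\pm1})=\tfrac17\pm\tfrac1{28},\qquad
\nu_s(b^{\pm1})=\tfrac17\pm\tfrac s{28},\qquad
\nu_s(c_0)=\nu_s(c_1)=\nu_s(t)=\tfrac17 .
\]
The mean of $\nu_s$ is $(a+sb)/14$. If $s$ is an irrational algebraic number of degree $d$, then Liouville's inequality gives $|\varphi_k(a+sb)|\ge c\,(k+1)^{1-d}$ for some $c>0$. Thus \eqref{eq:diophantine} holds. The functions $s\mapsto h(\nu_s)$ and $s\mapsto\ell(\nu_s)$ are therefore discontinuous at every such $s$, for instance at $\sqrt2$.

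\subsection{Large jumps of the entropy}

In Section \ref{sec:tree}, replace $\Z/2\Z$ by $\Z/q\Z$, and let $t$ rotate the fibre over $x_0$. In the proof of Proposition \ref{prop:splitting}, replace each symbol $*$ by a uniformly random power of $t$. This assigns to $\mu\in\Prob(S)$ a measure $\mu^{(q)}$ that depends continuously on $\mu$ and has a fixed finite generating support. The symbols $\sigma_j$ take eight values, so the same proof gives
\[
r(\mu)\log q\le h(\mu^{(q)})\le r(\mu)\log q+\log8,
\]
with the same function $r$. Fix $\mu$ with $r(\mu)>0$. The entropy at $\mu^{(q)}$ tends to infinity with $q$, while it is at most $\log 8$ for all rational approximations of $\mu$. As in Theorem \ref{th:symmetric}, the ratio between the values at nearby measures can thus be made arbitrarily large.

\section{Concluding remarks and further questions}\label{sec:concluding}

The proof of Theorem \ref{th:main} depends on walks with non-zero mean. For a symmetric measure, the escape probability on any Schreier graph is an effective conductance, so it is continuous on the symmetric part of $\Prob(S)$ by Rayleigh's monotonicity principle. The relations used for Theorem \ref{th:symmetric} shorten words, but they give no comparable bound on the entropy. Neither construction therefore decides the following question.

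\begin{question}
Is the entropy continuous on the set of symmetric measures in $\Prob(S)$?
\end{question}

\noindent Both of our groups are built from independent choices at infinitely many scales. This suggests a second question.

\begin{question}
Does Question \ref{q:main} have a positive answer for finitely presented groups?
\end{question}

\end{document}
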